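\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\dist}{dist}
\def\bC{\mathbb{C}}\def\bP{\mathbb{P}}\def\bQ{\mathbb{Q}}\def\bZ{\mathbb{Z}}\def\bS{\mathbb{S}}
\def\fg{\mathfrak{g}}\def\fh{\mathfrak{h}}\def\fs{\mathfrak{s}}
\def\cV{\mathcal{V}}\def\cP{\mathcal{P}}\def\cN{\mathcal{N}}\def\cS{\mathcal{S}}
\def\mb{\mathbf{M}_{\mathrm B}}
\def\la{\langle}\def\ra{\rangle}\def\eps{\varepsilon}

\begin{document}

\title[Cohomology jumps in large weight]{Cohomology jumps in large weight and variations of Hodge structure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
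Let $\rho$ be a Zariski dense representation of the fundamental group of a smooth complex projective variety $X$ in a simple algebraic group $G$. We show that if $H^1(X,V)\neq0$ for infinitely many irreducible representations $V$ of $G$, then either $\rho$ comes from a curve, or $\rho$ is a direct factor of an integral variation of Hodge structure. This is an analogue, for every simple group, of the theorem of Beauville and Simpson that a rank one local system with non-zero first cohomology comes from a curve or is torsion. We give applications to generic vanishing on surfaces, to relative Malcev completions, and to singular varieties.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Which local systems on a projective variety have first cohomology? In rank one there are only two sources: maps to curves, and torsion characters. The purpose of this article is to prove a dichotomy of the same kind for an arbitrary simple structure group.

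\subsection{Jump loci for simple groups}

Let $X$ be a smooth connected complex projective variety and $\Gamma=\pi_1(X)$. By Green--Lazarsfeld \cite{GL}, Beauville \cite{Be}, and Simpson \cite{Si2}, the characters $\chi$ of $\Gamma$ with $H^1(X,\chi)\ne0$ are pulled back from orbifold curves, apart from finitely many torsion characters. This is one of the basic restrictions on $\Gamma$. Arapura \cite{Ar} and Budur--Wang \cite{BW} extended the theory to open varieties. Budur--Rubi\'o \cite{BR} showed that the components of the jump loci through the trivial character remain tori for singular varieties with $W_0H^1=0$, while in general they are arbitrary.

In higher rank, the deformation theory of \cite{BR} gives local equations for the jump loci, but their global structure is largely unknown. In rank two it is described by Tran \cite{Tr}, using the classification of Corlette--Simpson \cite{CS}. That classification does not extend: in large rank there are families of local systems which are not pulled back from curves \cite{Si3}. Following Simpson and \cite{BW}, one expects local systems of geometric origin, and so integral variations of Hodge structure, to take the place of torsion characters.

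Let $G$ be a connected complex algebraic group with simple Lie algebra $\fg$, and let $\mb(X,G)$ be the $G$-character variety of $\Gamma$. For a dominant weight $\lambda$, let $V_\lambda$ denote the irreducible representation of $G$ of highest weight $\lambda$, and also the local system it defines through a given $\rho:\Gamma\to G$. Put
$$\Sigma_\lambda=\{\rho\in\mb(X,G)\mid H^1(X,V_\lambda)\ne0\}.$$
A single jump cannot force $\rho$ to be special, since every non-rigid $\rho$ has $H^1(X,\fg)\ne0$. We show that infinitely many jumps do.

We say that $\rho$ \emph{comes from a curve} if there is a surjective morphism from $X$ to a curve, with connected fibers, such that $\rho$ is central on the fundamental group of a general fiber. Let $\mb^\circ(X,G)$ be the set of Zariski dense $\rho$ which do not come from a curve. It is Zariski open, see Section \ref{secEnd}. We say that $\rho$ is a \emph{direct factor of an integral variation of Hodge structure} if each local system $V_\lambda$ is a direct summand of the complexification of a polarized $\bZ$-variation of Hodge structure.

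\begin{theorem}\label{thmMain}
For every infinite set $\Lambda$ of dominant weights, the set
$$\mb^\circ(X,G)\cap\bigcap_{\lambda\in\Lambda}\Sigma_\lambda$$
is finite, and each of its points is a direct factor of an integral variation of Hodge structure.
\end{theorem}

No rigidity is assumed, and the weights are not required to be regular or generic. The main step is the following vanishing theorem.

\begin{theorem}\label{thmVan}
Let $\rho\in\mb^\circ(X,G)$. If the Higgs field of $\rho$ is not nilpotent, then $H^1(X,V_\lambda)=0$ for all but finitely many $\lambda$.
\end{theorem}

The closest earlier statement is Raghunathan's vanishing theorem for cocompact lattices \cite{Ra}, whose proof uses homogeneity. For $SU(n,1)$ it leaves the symmetric powers of the standard representation and their duals as exceptions, and each of these occurs for a suitable lattice \cite[Ch.~VIII]{BoW}. For general linear groups, the growth of cohomology in $\lambda$ is studied asymptotically in \cite{GS}.

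\subsection{Applications}

\begin{corollary}\label{corGV}
Suppose that $\rho\in\mb^\circ(X,G)$ is not a direct factor of an integral variation of Hodge structure. This holds, for example, if some trace of $\rho$ is not an algebraic integer.

(1) The prounipotent radical of the completion of $\Gamma$ relative to $\rho$ is finitely generated.

(2) If $X$ is a surface, then for all but finitely many $\lambda$ one has $H^i(X,V_\lambda)=0$ for $i\ne2$, and $\dim H^2(X,V_\lambda)=\chi_{\rm top}(X)\dim V_\lambda$.
\end{corollary}

For an irreducible variety $Y$ and a local system $V$, write $W_0H^1(Y,V)$ for the kernel of the pullback to the normalization. For constant coefficients this is the weight-zero part which appears in \cite{BR}.

\begin{corollary}\label{corSing}
Let $Y$ be an irreducible projective variety and $\rho:\pi_1(Y)\to G$. Suppose that the pullback of $\rho$ to a resolution satisfies the hypothesis of Corollary \ref{corGV}. Then $H^1(Y,V_\lambda)=W_0H^1(Y,V_\lambda)$ for all but finitely many $\lambda$. If $Y$ is unibranch, these groups vanish.
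\end{corollary}

As in rank one, the weight-zero part is unconstrained. If $Y$ is obtained from $X$ by identifying two points, then $\pi_1(Y)=\Gamma*\bZ$, and every Zariski dense representation of $\Gamma$ extends in a family with $H^1(Y,V_\lambda)\neq0$ for all $\lambda$. We do not treat open varieties, and we do not determine which variations of Hodge structure occur in Theorem \ref{thmMain}.

\subsection{Strategy}

Theorem \ref{thmVan} reduces to surfaces. Suppose there are harmonic one-forms with values in $V_\lambda$, for $\lambda\to\infty$. Pairing them with highest weight vectors gives closed currents on a sphere bundle over $X$. Flat bundles of large weight were treated semiclassically in this spirit by Bismut--Ma--Zhang \cite{BMZ}.

We first show that these currents concentrate on an algebraic curve. The functions which are small on them form an ideal closed under Jacobian minors, like Kohn's ideal of subelliptic multipliers \cite{Ko}. To control its zero set we need a transcendence statement, playing the part of the Ax--Lindemann theorem in \cite{BR}. It comes from the twistor family of flat connections, whose parallel transport has an essential singularity at the Dolbeault point.

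We then show that no curve can carry the currents. They would define a nef divisor on a possibly infinite configuration of curves with small monodromy, and such a configuration is negative. This step is related to Nori's weak Lefschetz theorem \cite{No}.

Theorem \ref{thmMain} follows from the compactness of the nilpotent cone, together with the counting argument of Esnault--Groechenig \cite{EG} in the form of Klevdal--Patrikis \cite{KP}.

\subsection{Organization}
Section \ref{secHB} contains preliminaries and the transcendence lemma. Section \ref{secCur} constructs the currents. Sections \ref{secConc} and \ref{secCurve} carry out the two steps above and prove Theorem \ref{thmVan}. Theorem \ref{thmMain} and the corollaries are proved in Section \ref{secEnd}.

\section{Harmonic bundles}\label{secHB}

\subsection{Notation}
We use \cite{Co,Si1}. Let $K\subset G$ be a maximal compact subgroup and $\la\ ,\ \ra$ the Killing form. For Zariski dense $\rho$, the flat principal bundle has a real analytic harmonic reduction $Z\to X$ to $K$. The flat connection decomposes as
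$$D=\nabla+\Psi,\qquad\nabla=\partial+\bar\partial,\qquad\Psi=\theta+\theta^*,$$
where $\nabla$ is a $K$-connection and $\theta$ is the Higgs field. Set $D'=\partial+\theta^*$ and $D''=\bar\partial+\theta$. A one-form with values in $V_\lambda$ is harmonic if and only if it is killed by $D'$ and $D''$.

The connections
$$D_\zeta=\nabla+\zeta^{-1}\theta+\zeta\theta^*\qquad(\zeta\in\bC^*)$$
are flat. Their monodromy $\rho_\zeta$ is holomorphic in $\zeta$, and $\rho_1=\rho$. The operator $\bar\partial+\zeta\theta^*$ defines a holomorphic $G$-bundle $\cP$ on $X\times\bC$. In a local holomorphic frame of $\cP$, flat sections are the solutions of $\zeta\partial+\Omega$, where $\Omega$ is holomorphic and $\Omega|_{\zeta=0}=\theta$.

\subsection{Flat objects which are meromorphic at $\zeta=0$}

\begin{lemma}\label{lemGrowth}
Let $F\subset X$ be a holomorphic disc with coordinate $x$. Let $j$ be a flat meromorphic section, over $F\times\bC$, of the bundle associated with $\cP$ and a $G$-variety. If the general value of $j$ has finite stabilizer, then $\theta(\partial_x)$ is nilpotent.
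\end{lemma}

\begin{proof}
Fix a general $x_0$, and let $g(x,\zeta)$ be the parallel transport from $x_0$, in a faithful representation. It solves $g\cdot j(x_0,\zeta)=j(x,\zeta)$, an equation with finitely many solutions. So the entries of $g$ are algebraic over the field of meromorphic germs at $(x_0,0)$. They are holomorphic for $\zeta\ne0$, hence $\zeta^Ng$ is holomorphic for some $N$. At $x_0$, the matrix $(\zeta\partial_x)^{N+1}g$ is therefore $O(\zeta)$. By the differential equation it tends to $(-\theta(\partial_x))^{N+1}$.
\end{proof}

\begin{lemma}\label{lemInv}
Assume that $\theta$ is not nilpotent. Let $U$ be a $G$-module and $X'\subset X$ a small ball. Let $L$ be a subspace of the associated bundle, meromorphic on $X'\times\bC$ and flat. Then $L$ is a $G$-submodule for general $\zeta$.
\end{lemma}

\begin{proof}
By flatness $L$ extends to $\tilde X\times\bC^*$, where $\tilde X$ is the universal cover. It is meromorphic along an open part of the irreducible divisor $\zeta=0$, hence on all of $\tilde X\times\bC$ by Levi's extension theorem. The same then holds for its translates under $\Gamma$.

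In a flat frame, $L$ is a subspace of $U\otimes k$, where $k$ is the field of meromorphic functions on $\bC^*$. The map $\rho_\zeta:\Gamma\to G(k)$ has Zariski dense image, because $\rho_1$ does. So the common stabilizer of the translates of $L$ is normal in $G_k$. If $L$ is not a submodule, this stabilizer is finite, and it is already the stabilizer of finitely many translates. Applied to these on general discs, Lemma \ref{lemGrowth} shows that $\theta$ is nilpotent.
\end{proof}

\subsection{Two auxiliary lemmas}

The eigenvalues of $\operatorname{ad}\theta$ become holomorphic one-forms on a smooth generically finite cover of $X$. Passing to this cover is injective on $H^1$ and preserves Zariski density. If $\rho$ comes from a curve on the cover, then $X$ is covered by divisors with finite monodromy. The Shafarevich map \cite{Kol} then has a one-dimensional base, so $\rho$ comes from a curve on $X$. For Theorem \ref{thmVan} we may therefore assume that the eigenforms are defined on $X$.

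\begin{lemma}\label{lemRank}
Under the hypotheses of Theorem \ref{thmVan}, there are eigenforms with $\eta_1\wedge\eta_2\ne0$.
\end{lemma}

\begin{proof}
Suppose first that all eigenforms are pulled back by a fibration over a curve, with local coordinate $t$. Along a general fiber $F$, the semisimple part of $\theta$ is $c\,dt$, where $c\neq0$ is a holomorphic section of $\fg|_F$ commuting with $\theta$. Such a section is flat. So the monodromy of $F$ is not dense. Being normal, it is central, and $\rho$ comes from a curve.

If the lemma fails, the Castelnuovo--de Franchis theorem now shows that all eigenforms are constant multiples of one form $\eta\ne0$. Let $a$ be the map from $X$ to the quotient of its Albanese variety by the largest abelian subvariety on which $\eta$ vanishes. By the first paragraph $\dim a(X)\ge2$. The zero set of $\eta$ has finite image under $a$, so the preimage $F$ of a general hyperplane section misses it. As before $\fg|_F$ has a non-zero flat section. This is impossible, because $\pi_1(F)\to\Gamma$ is onto by the Lefschetz theorem.
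\end{proof}

The next lemma is Siegel's counting argument.

\begin{lemma}\label{lemSiegel}
Let $\Xi\subset\bC^N$ be a connected locally closed complex submanifold of dimension $e$, and $o\in\Xi$. Suppose that a non-empty open subset of $\Xi$ is covered by irreducible algebraic varieties of bounded degree, each having a local branch at $o$ contained in $\Xi$. Then the Zariski closure of $\Xi$ has dimension $e$.
\end{lemma}

\begin{proof}
By B\'ezout's theorem there is a constant $c$ with the following property. A polynomial of degree $\le n$ whose restriction to $\Xi$ has order $>cn$ at $o$ vanishes on all the given varieties, hence on $\Xi$. So the polynomials of degree $\le n$ restrict to a space of dimension $O(n^e)$.
\end{proof}

\section{Harmonic forms of large weight}\label{secCur}

\subsection{Setting}
In Sections \ref{secCur}--\ref{secCurve} we assume that Theorem \ref{thmVan} fails. Cutting by general hyperplanes, we may suppose that $X$ is a surface, with K\"ahler form $\omega$ and with eigenforms satisfying $\eta_1\wedge\eta_2\ne0$. We have a sequence of weights with $\hbar:=|\lambda|^{-1}\to0$, and harmonic one-forms $u$ with values in $V_\lambda$ and $\|u\|_{L^2}=1$.

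The index of the sequence is suppressed. Limits and estimates are taken along a fixed non-principal ultrafilter. A quantity is \emph{negligible} if it is $O(\hbar^c)$ for some $c>0$.

\subsection{The currents}
Sections of associated bundles are equivariant functions on $Z$. The action of $y\in\fg_x$ on them is given by a complex vector field on the fiber $Z_x$, which is real when $y^*=-y$. Thus $D'$ and $D''$ act as derivations on scalar horizontal forms on $Z$. We integrate horizontal $4$-forms using the Haar probability measure on the fibers. Forms which are $D'$-exact or $D''$-exact have integral zero.

Let $\iota$ be complex conjugation multiplied by $(-1)^q$ on forms of type $(p,q)$. Then
\begin{equation}\label{eqIota}
\iota D'=D''\iota,\qquad\iota D''=-D'\iota,\qquad\iota^2=-1\text{ on one-forms.}
\end{equation}

Let $v_\lambda$ be a unit highest weight vector. Define a scalar horizontal one-form by the Hermitian product
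$$\hat u(z)=(\dim V_\lambda)^{1/2}\,(u,zv_\lambda),\qquad z\in Z.$$
It is killed by $D'$ and $D''$. By Schur orthogonality the fiber average of $|\hat u|^2$ is $|u|^2$. Write $\hat u=a+\bar b$ with $a,b$ of type $(1,0)$, and put
$$\alpha=i\,\hat u\wedge\iota\hat u=T-i(a\wedge b+\bar a\wedge\bar b),\qquad T=i\,a\wedge\bar a+i\,b\wedge\bar b .$$
By (\ref{eqIota}),
\begin{equation}\label{eqClosed}
D'\alpha=D''\alpha=0 .
\end{equation}
The measure $\mu=\omega\wedge\alpha=\omega\wedge T$ is a fixed multiple of $|\hat u|^2\,\mathrm{vol}$, and it dominates $\alpha$. The fiber average $T_0$ of $T$ is a closed positive $(1,1)$-form on $X$ of fixed mass. By Lelong's inequality, its mass on a ball of radius $r$ is $O(r^2)$.

For a $(1,0)$-form $\beta$ put $|\beta|_T=|\beta\wedge a|+|\beta\wedge b|$. For a general one-form put $|\beta|_T=|\beta^{1,0}|_T+|\overline{\beta^{0,1}}|_T$. Then
\begin{equation}\label{eqCS}
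|\beta\wedge\gamma\wedge\alpha|\le\mathrm{const}\cdot|\beta|_T\,|\gamma|_T .
\end{equation}
For the terms containing $a\wedge b$, this is the Pl\"ucker relation among four vectors in a plane.

Let $\bS\to X$ be the bundle of Hermitian elements of $\fg$ of norm one. Identify $\lambda$ with a Hermitian element of $\fg$ by the Killing form, and map $Z$ to $\bS$ by $\xi=\hbar\operatorname{Ad}(z)\lambda$. The operators $D',D''$ are also defined on $\bS$, and they commute with pullback. All test forms will be taken on the fixed manifold $\bS$.

\begin{lemma}\label{lemEst}
(1) For every real vector field $v$ on $X$, $\int\la\Psi(v),\xi\ra^2\,d\mu=O(\hbar)$.

(2) The $\hbar^2$-neighborhood of a fixed smooth curve in $X$ has $\mu$-measure $O(\hbar)$.
\end{lemma}

\begin{proof}
A bounded element of $\fg$ acts on $V_\lambda$ with norm $O(|\lambda|)$. Take a local orthonormal frame $e_k$ on $X$, and let $c_k$ and $\hat c_k$ be the difference and the sum of exterior and interior multiplication by $e_k$. Then
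$$D+D^*=\sum c_k\nabla_k+\sum\hat c_k\Psi(e_k).$$
Every $c_k$ anticommutes with every $\hat c_l$. So the square of this operator is $\nabla^*\nabla+\sum\Psi(e_k)^2$, plus terms of order zero which involve curvature, $\nabla\Psi$ and $[\Psi(e_k),\Psi(e_l)]$. These terms are $O(|\lambda|)$. Hence
$$\|\nabla u\|^2+\sum\|\Psi(e_k)u\|^2=O(|\lambda|).$$
The Kato and Sobolev inequalities give $\|u\|_{L^4}^2=O(|\lambda|)$. Part (2) follows by Cauchy--Schwarz, since the neighborhood has volume $O(\hbar^4)$.

For bounded Hermitian $y$ we have
$$yzv_\lambda=|\lambda|\la y,\xi\ra\,zv_\lambda+\sum_\beta t_\beta(z)\,zf_\beta v_\lambda .$$
Here the $f_\beta$ are negative root vectors, the $t_\beta$ are bounded, and $|f_\beta v_\lambda|^2=O(|\lambda|)$. Pair this with $u$ and apply Schur orthogonality. The fiber average of $\la y,\xi\ra^2|\hat u|^2$ is then $O(\hbar^2|yu|^2+\hbar|u|^2)$, which gives (1).
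\end{proof}

\section{Concentration on a curve}\label{secConc}

\begin{proposition}\label{propConc}
There is an algebraic curve $C\subset X$, possibly reducible, such that $\int\dist(x,C)\,d\mu$ is negligible.
\end{proposition}

The proof occupies this section.

\subsection{The ideal of negligible functions}
Consider the ring of complex-valued real analytic functions on $\bS$ which are polynomial on the fibers. It is Noetherian by \cite{Fr}. Let $J$ be the ideal of functions $g$ for which $\int|g|\,d\mu$ is negligible, and let $S\subset\bS$ be its zero set. By the \L ojasiewicz and H\"older inequalities, $\int\dist(\cdot,S)\,d\mu$ is negligible. Hence $J$ is the full ideal of $S$. By Lemma \ref{lemEst}, the functions $\la\theta(v),\xi\ra$ and $\la\theta^*(v),\xi\ra$ vanish on $S$. It suffices to show that $S$ projects into a curve.

Let each of $\beta_1,\beta_2,\beta_3$ be of the form $D'g$ or $D''g$ with $g\in J$. Let $h$ be the value of $\beta_1\wedge\beta_2\wedge\beta_3$ on three analytic vector fields. In dimension four, every two-form lies in the ideal generated by three independent one-forms. By Cramer's rule, $|h|^2\omega=\sum\beta_k\wedge\gamma_k$ with smooth $\gamma_k$. Multiply by $\alpha$ and integrate by parts using (\ref{eqClosed}). This shows that $\int|h|^2d\mu$ is negligible, so $h\in J$.

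Consequently, at each point of $S$ the space
$$E=\operatorname{span}\{D'g,\ D''g\mid g\in J\}\subset T^*X\otimes\bC$$
has dimension at most two. It is stable under $\iota$, so it is a vector space over the quaternions. Thus $\dim E$ is $0$ or $2$, and two such planes over the same point of $X$ are either equal or complementary. Let $\Pi\subset TX\otimes\bC$ be the annihilator of $E$.

We now complexify. All our bundles and operators extend holomorphically to a neighborhood $X_\bC$ of the diagonal in $X\times\bar X$, whose points we write as $(x,\bar y)$. Parallel transport by $\bar\partial+\zeta\theta^*$ in the variable $\bar y$ locally identifies the extended bundle with the pullback of $\cP$ by the first projection.

Let $\cV$ be the analytic set, in the total space of $\fg$ over $X_\bC$, defined by a minimal prime of $J$. Let $B\subset X_\bC$ be the irreducible analytic set which it dominates. The fibers $\cV_b$ are algebraic, of bounded degree. Since $J$ is the ideal of $S$, real points are Zariski dense in $\cV$. We work near a general real point. There $\cV$ is smooth, it is the complexification of $S$, and $\cV\to B$ is a submersion. For $v=v'+v''\in\Pi$, decomposed by type, the vector fields $D'_v$ and $D''_v$ are tangent to $\cV$.

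If $B\ne X_\bC$, then $E=\operatorname{span}(\partial g,\bar\partial g)$ for any real local equation $g$ of $B$ with $dg\neq0$. In particular $\dim B\ge2$. If $\dim B=2$, both projections of $B$ have rank one. Each local branch of $B$ is then a product of two curve germs, so the real points of $B$ form a complex analytic subset of $X$ of dimension at most one.

It remains to rule out $\dim B\ge3$, which we assume from now on. Then $B\to X$ is a submersion at general points. So we may assume $\eta_1\wedge\eta_2\ne0$ at $x$, and we may apply Lemma \ref{lemInv} to flat objects on $B$ by restricting them to a local section of $B\to X$.

Let $W_b$ be the linear span of the germ of $\cV_b$. It is non-zero and orthogonal to the values of $\theta$, so it is not a $G$-submodule. If $E=0$, then $W$ is flat for every $D_\zeta$, contrary to Lemma \ref{lemInv}. Hence $\dim E=\dim\Pi=2$.

\subsection{The plane $\Pi$ does not depend on $\xi$}
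This is clear if $\dim B=3$. Let $B=X_\bC$, and suppose that $\Pi$ varies along the real fibers. A flat frame for $D$ gives a map $\tau:\cV\to\fg$, of constant rank near our point $(b,\xi)$. The kernel of $d\tau$ contains the horizontal lift of $\Pi$. Let $\Xi$ be the image germ.

Let $F$ be the manifold of nearby $b'$ such that $\tau(\cV_{b'})$ contains $o=\tau(b,\xi)$. Its tangent space contains $\Pi(b,\xi)$. There are real points $(b,\xi')$ nearby at which $\Pi(b,\xi')$ is complementary to $\Pi(b,\xi)$. At these points $\tau:\cV|_F\to\Xi$ is a submersion. By Lemma \ref{lemSiegel}, the Zariski closure $\bar\Xi$ has the same dimension as $\Xi$.

The preimage of $\cV$ over the universal cover has finitely many irreducible components. By analytic continuation, $\bar\Xi$ is the Zariski closure of the image of one of them. So $\bar\Xi$ is invariant under a subgroup of finite index in $\Gamma$, hence under $G$. It defines a fiber bundle over $X_\bC$, in which $\cV$ has codimension at most two.

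We claim that the two equations $\la\theta,\xi\ra=0$ cannot both hold on a hypersurface in a non-zero adjoint orbit $O$. At a smooth point $\xi$ of such a hypersurface their differentials are dependent, so $[\theta(w),\xi]=0$ for some $w\ne0$. The semisimple part of $\theta(w)$ then commutes with $\xi$, and it is non-zero because $\eta_1\wedge\eta_2\neq0$. All these semisimple parts lie in one Cartan subalgebra. So the hypersurface lies in finitely many fixed loci of non-trivial tori. These are proper symplectic submanifolds of $O$, of codimension at least two. This proves the claim.

It follows that $\cV$ is a component of $\{\xi\in\bar\Xi\mid\la\theta,\xi\ra=0\}$. The ideal defining this set is stable under $D''$, because $\bar\partial\theta=0$ and $\theta\wedge\theta=0$. So is its radical. Thus $D''g$ vanishes on $\cV$ for every equation $g$ of $\cV$. By (\ref{eqIota}) we get $E=0$, a contradiction.

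\subsection{A projector which is flat along $\Pi$}\label{subProj}
Now $\Pi$ is a distribution on $B$. At real points $W$ is self-adjoint, so the Killing-orthogonal projector $p\in\End\fg$ onto $W$ is defined. It is killed by $D'_v$ and $D''_v$ for $v\in\Pi$. Hence $D_\zeta p$ vanishes on
$$\Pi_\zeta=\{\zeta v'+v''\mid v\in\Pi\}.$$
In a $D_\zeta$-flat frame, $p$ becomes a holomorphic map $B\to\End\fg$ of generic rank $r\le2$. By Lemma \ref{lemInv}, $r\ge1$. Let $R_\zeta$ be its image germ.

Call an object \emph{moderate} if it is meromorphic in $(b,\zeta)\in B\times\bP^1$ when it is read in the fiber over $b$, and not in the flat frame. The iterated $D_\zeta$-derivatives of $p$ are Laurent polynomials in $\zeta$. So the $k$-jet $j_k$ of the submanifold $R_\zeta$ at $p(b)$ is moderate. It is flat along $\Pi_\zeta$.

Let $\fs_\zeta\subset\fg$ consist of the elements whose vector fields on $\End\fg$ are tangent to $R_\zeta$. This subspace is flat in all directions. It is cut out by linear equations depending rationally on the $j_k$, so it is moderate. By Lemma \ref{lemInv}, it is $0$ or $\fg$.

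Suppose it is $\fg$. Then the centralizer of $p$ is a proper subalgebra of codimension at most two, which at real points is self-adjoint, hence reductive. This forces $\fg=\mathfrak{sl}_2$. But then all eigenforms are proportional, which is excluded.

So $\fs_\zeta=0$. Fix $k$ large. At a general point, no non-zero element of $\fg$ moves $j_k$ in a direction tangent to the $k$-th prolongation of $R_\zeta$. In particular $j_k$ has finite stabilizer.

If $\Pi$ contains a field $w\neq0$ of type $(1,0)$, apply Lemma \ref{lemGrowth} to $j_k$ on its integral curves. It shows that $\theta(w)$ is nilpotent, which contradicts $\eta_1\wedge\eta_2\ne0$. This disposes of the case $\dim B=3$. By the symmetry $\iota$, there remains only the case where $B=X_\bC$ and $\Pi$ is transverse to both $T^{1,0}$ and $T^{0,1}$.

\subsection{The transverse case}
Here $\Pi_\zeta$ extends to $\zeta\in\bP^1$, with $\Pi_0=T^{0,1}$ and $\Pi_\infty=T^{1,0}$. These planes are pairwise complementary. We will show that the connections $D_\zeta$ are pulled back from an algebraic family, and deduce that their monodromy is finite.

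By Rosenlicht's theorem, rational invariants separate the general orbits in the Zariski closure of the $G$-translates of the values of $j_k$. By \ref{subProj} we can choose $r$ invariants which restrict to local coordinates on $R_\zeta$. They give moderate functions $f_1,\dots,f_r$.

The derivatives of $p$ of all orders with respect to these coordinates are moderate. They span the linear span of $R_\zeta$, which is flat. By Lemma \ref{lemInv} it is a $G$-module $U$, and $U$ is non-trivial because it contains $p$. In a basis of $U$ made of such derivatives,
$$D_\zeta=d+\sum N_l\,df_l ,$$
where the matrices $N_l$ are moderate and are locally functions of $(f,\zeta)$.

The projector $p$ continues meromorphically to the connected finite branched cover $B'$ of $X_\bC$ which parametrizes the irreducible components of the general fibers of $\cV$. We obtain a meromorphic map $\pi=(\zeta,f,N)$ on $B'\times\bP^1$. It has rank $r+1$ and is constant along $\Pi_\zeta$.

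The curves $\pi(b,\bP^1)$ are algebraic of bounded degree. Those through a general point of the image fill an open subset of it, since the $\Pi_\zeta$ are pairwise complementary. By Lemma \ref{lemSiegel}, the Zariski closure $Y$ of the image has dimension $r+1$. Therefore $\mathcal A=d+\sum N_l\,df_l$ is a rational flat connection along the fibers of $\zeta:Y\dashrightarrow\bP^1$.

Replace $Y$ by a smooth projective model on which $\zeta$ is a morphism. Since $\pi$ is generically a submersion, after finitely many blow-ups $B'\times\{0\}$ and $B'\times\{\infty\}$ dominate prime divisors $Y_0$ and $Y_\infty$. Indeed, blowing up an image of higher codimension lowers the order of vanishing of the pullback of a local volume form. Both divisors have multiplicity one in their fibers, since sections meet them at general points. The map $\pi(\cdot,0)$ depends locally only on $x$, and $\pi(\cdot,\infty)$ only on $\bar y$. Hence $B'$ dominates $Y_0\times Y_\infty$. From each of $Y_0,Y_\infty$ remove the critical points of $\zeta$ and the other components of the polar divisor of $\mathcal A$.

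Let $\cS$ be the Zariski closure of the family $\pi(b,\cdot)$ in the space of sections of $Y\to\bP^1$. Shrink $\cS$ so that it is smooth and evaluation at $0$ and $\infty$ is a dominant morphism $\cS\to Y_0\times Y_\infty$. Pull $\mathcal A$ back to $\cS\times\bP^1$. After shrinking again, each polar component $P$ is either a fiber $\cS\times\{\zeta\}$, or dominates both factors.

In the second case the local monodromy around $P$ is trivial. To see this, note that $P$ is locally a graph $\zeta=\zeta_P(s)$ with $\zeta_P$ non-constant and algebraic. As $B'$ is Zariski dense in $\cS$, the function $\zeta_P$ is non-constant on $B'$. So for an open set of values $\zeta$, some disc in $B'\times\{\zeta\}$ meets $P$ transversally. On this disc $\mathcal A$ is the regular connection $D_\zeta$ written in a meromorphic frame, and it has no monodromy. The local monodromy is locally constant, up to conjugacy, along $P\cap(\cS\times\{\zeta\})$. So it is trivial on an open subset of $P$, and then at the general point of $P$ by analytic continuation.

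Thus, for all but finitely many $\zeta$, the connection defines a representation $\rho'_\zeta$ of $\pi_1(\cS)$, holomorphic in $\zeta$. Suppose that a loop in $\cS$ becomes null-homotopic in $Y_0$. Near the image of a null-homotopy, $Y\to\bP^1$ is a submersion and $\mathcal A$ has no poles off $Y_0$. So $\rho'_\zeta$ kills the loop for small $\zeta$, hence for all $\zeta$. The same holds for $Y_\infty$.

The image of $\pi_1(\cS)$ in $\pi_1(Y_0)\times\pi_1(Y_\infty)$ has finite index. So these two kinds of loops generate a subgroup of finite index, and $\rho'_\zeta$ has finite image. But on the complement of an analytic subset of $B'$, it pulls back to the action of $\rho_\zeta$ on $U$. This action has infinite image for general $\zeta$. The contradiction proves Proposition \ref{propConc}. \qed

\section{Proof of Theorem \ref{thmVan}}\label{secCurve}

We may assume that $C=\bigcup C_i$ has simple normal crossings. Indeed, the forms $u$ remain harmonic on a blow-up with centers over $C$. Their norms change by bounded factors, since the mass of $T_0$ is cohomological. The new K\"ahler form is bounded by the old one times a negative power of the distance to $C$, so Proposition \ref{propConc} persists.

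\subsection{Measures on the components}
Write $\bS_i=\bS|_{C_i}$.

\begin{lemma}\label{lemSlice}
There are $0<c\le1$ and positive measures $\mu_i$ on $\bS_i$ such that, for horizontal two-forms $\beta$ on $\bS$ and horizontal one-forms $\gamma$ on $\bS_i$,
\begin{align}
\int\beta\wedge\alpha&=\sum_i\int\frac{\beta|_{C_i}}{\omega}\,d\mu_i+O(\hbar^c\|\beta\|_{C^1}),\label{eqSlice}\\
\int\frac{D\gamma}{\omega}\,d\mu_i&=O(\hbar^c\|\gamma\|_{C^2}).\label{eqInv}
\end{align}
\end{lemma}

\begin{proof}
Use charts $(x,z)$ in which $C$ has equation $s=z$ or $s=xz$. For a cutoff function $\chi$, the integral
$$\int\chi\,dd^c|s|^2\wedge T_0=\int|s|^2\,dd^c\chi\wedge T_0$$
is negligible. So $|ds|_T^2$ has negligible integral.

If $s=xz$, it follows that $|z|^4|dx|_T^2$ and $|x|^4|dz|_T^2$ have negligible integrals. So does $|dx|_T|dz|_T$, as one sees by treating a ball of radius a small power of $\hbar$ separately, with Lelong's inequality.

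By (\ref{eqCS}), only the term of $\beta$ in $dx\wedge d\bar x$ contributes, together with the term in $dz\wedge d\bar z$ when $s=xz$. The integral of $|z|$ against the positive measure $i\,dx\wedge d\bar x\wedge T$ is negligible, and symmetrically at a node. Projecting these measures to the branches and using a partition of unity gives (\ref{eqSlice}).

For (\ref{eqInv}), extend $\gamma$ to $\bS$ so that it restricts to zero, as a form, over the other components. Then apply (\ref{eqSlice}) and (\ref{eqClosed}) to $\beta=D\gamma$.
\end{proof}

Put $\eps=\hbar^{c/10}$. For functionals of $f$, the sign $\approx$ means equality up to $O(\hbar^{c'}\|f\|_{C^N})$, with $c'>0$ and $N$ independent of $f$.

Take real and imaginary parts in (\ref{eqInv}), with $\gamma$ real. This shows that the estimate holds separately for the two terms of $D=\nabla+\Psi$. Now take $\gamma=f\,\omega(v,\cdot)$. We find that $\mu_i$ is invariant, up to $\approx$, under two kinds of flows:
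\begin{itemize}
\item the $\nabla$-horizontal lifts of Hamiltonian flows on $C_i$;
\item the vertical flows $\operatorname{Ad}\exp(it\Psi(v))$, for $v$ tangent to $C_i$.
\end{itemize}

A \emph{bump} at $x\in C_i$ is a two-form $\tau$ on $C_i$, supported within $O(\eps)$ of $x$, with $\|\tau\|_{C^N}=O(\eps^{-2-N})$. By (\ref{eqSlice}) and Lelong's inequality, the $\mu_i$-measure over its support is $O(\eps^2)$. If $\int\tau=0$, then $\tau=d\gamma$ with $\gamma=O(\eps^{-1})$ supported in a similar disc. Applying (\ref{eqInv}) to $f\gamma$ gives $\int f\,(\tau/\omega)\,d\mu_i\approx0$. Hence there is a positive measure $m_{i,x}$ of bounded mass on the fiber $\bS_x$ such that
\begin{equation}\label{eqBump}
\int f\,\frac\tau\omega\,d\mu_i\approx m_{i,x}(f)\int_{C_i}\tau
\end{equation}
for all bumps at $x$. If $\nabla f=0$, then (\ref{eqBump}) also holds for every fixed two-form $\tau$, which differs from a bump by an exact form. Taking $f=1$, we see that the mass of some $m_{i,x}$ has positive limit.

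Every embedded arc is a trajectory of a Hamiltonian flow, and such flows move bumps to bumps. So, up to $\approx$, the measures $m_{i,x}$ are preserved by $\nabla$-parallel transport along each fixed path in $C_i$, and by each $\operatorname{Ad}\exp(i\Psi(v))$ with $v\in T_xC_i$. By Lemma \ref{lemEst}, $m_{i,x}(\la\Psi(v),\xi\ra^2)$ is negligible.

\subsection{A nef configuration of curves}
Consider sequences $W$ of complex subspaces of $\fg_x$ of fixed dimension. Identify two sequences if their distance in the Grassmannian is negligible. Define the \emph{weight}
$$m_{i,x}[W]=\sup_{\delta>0}\ \lim\ m_{i,x}\{\xi\mid\dist(\xi,W)\le\hbar^\delta\}.$$
It depends only on the class of $W$ and on the measure up to $\approx$, as one sees with cutoff functions at scale $\hbar^\delta$. Let $d\ge1$ be the least dimension for which some weight, for some $i$ and $x$, is positive.

Let $W,W'$ be distinct classes of dimension $d$. There is a unit linear form vanishing on $W'$ whose restriction to $W$ is not negligible. A point $\xi$ which is $\hbar^\delta$-close to both $W$ and $W'$ is therefore $\hbar^{\delta/2}$-close to a hyperplane of $W$. By the minimality of $d$, such points have limit measure zero. So the weights of the $d$-dimensional classes at $(i,x)$ have a finite sum.

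Parallel transport and the vertical flows preserve weights. So the group which they generate at $x$ has finite orbits on the $d$-dimensional classes of positive weight. One-parameter subgroups act trivially on finite sets. This applies to the vertical flows transported to $x$, and to the restricted holonomy group, which is a connected Lie group.

The pairs $(x,[W])$ with $\dim W=d$ and $m_{i,x}[W]>0$ thus form a disjoint union of finite unramified covers of $C_i$. Over each node of $C$, glue the points with the same $[W]$. Let $A$ be a connected component of the result. It is a nodal curve, possibly with infinitely many components, and $A\to C$ is locally an embedding.

Each component $A_v$ covers some $C_i$ with degree $n_v$, and has a constant weight $m_v>0$. We have $\sum n_vm_v<\infty$. Put $A_v^2=n_vC_i^2$, and for $w\ne v$ let $A_v\cdot A_w$ be the number of common points.

\begin{lemma}\label{lemNef}
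For every $v$, $\ \sum_wm_w\,A_w\cdot A_v\ge0$.
\end{lemma}

\begin{proof}
Take $(x,[W])\in A_v$. The fixed locus in the Grassmannian of the stabilizer of $[W]$ is already the fixed locus of finitely many of its elements. By the \L ojasiewicz inequality, we may choose the representative $W$ exactly fixed. Transporting it gives an $n_v$-valued subbundle $W_1,\dots,W_{n_v}$ on $C_i$, which is $\nabla$-parallel and stable under $\Psi(TC_i)$. Extend it to a tubular neighborhood by radial parallel transport.

Choose a cutoff function $0\le\chi\le1$, equal to $1$ near $0$ and to $0$ on $[1,\infty)$. For small $\delta>0$ put
$$f=\sum_l\chi\big(\hbar^{-2\delta}\dist(\xi,W_l)^2\big).$$
Over $C_i$, both $\nabla f$ and $Df$ vanish in the tangent directions. So if $C_i=\{z=0\}$ locally,
$$|Df|_T=O(\hbar^{-2\delta})\,(|z||\hat u|+|dz|_T).$$
Let $s$ be the canonical section of $\mathcal O(C_i)$, and fix a metric on this bundle with Chern form $\Theta$. By (\ref{eqSlice}), the integral of $|dz|_T^2$ over $|s|\le\eps$ is $O(\eps^2)$. Hence, for $\delta$ small,
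\begin{equation}\label{eqEnergy}
\int_{|s|\le\eps}|Df|_T^2\quad\text{is negligible.}
\end{equation}

Let $\kappa$ be smooth and convex, constant on $(-\infty,-1]$, with $\kappa(t)=t$ for $t\ge0$. Set
$$\phi_\eps=\kappa\big(\log(|s|^2/\eps^2)\big)+\log\eps^2,\qquad\Theta_\eps=\Theta+dd^c\phi_\eps .$$
The form $\Theta_\eps$ is supported in $|s|\le\eps$ and is bounded below by a fixed multiple of $-\omega$. It restricts to $\Theta$ on $C_i$. On each other component it restricts to a bump of integral one at every point of intersection with $C_i$.

Let $\eps'=\hbar^2$ and $\psi=\phi_\eps-\phi_{\eps'}$. This function is supported in $|s|\le\eps$ and is $O(|\log\hbar|)$. The measures $\Theta_\eps\wedge T_0$ and $\Theta_{\eps'}\wedge T_0$ have bounded total variation, by the lower bound and because their integrals are cohomological. Therefore
$$\int d\psi\wedge d^c\psi\wedge T_0=-\int\psi\,(\Theta_\eps-\Theta_{\eps'})\wedge T_0=O(|\log\hbar|).$$
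By (\ref{eqClosed}), (\ref{eqCS}) and (\ref{eqEnergy}),
$$\int f\,(\Theta_\eps-\Theta_{\eps'})\wedge\alpha=-\int Df\wedge d^c\psi\wedge\alpha\longrightarrow0 .$$
Lemma \ref{lemEst}(2) gives $\lim\int f\,\Theta_{\eps'}\wedge\alpha\ge0$. The same then holds for $\Theta_\eps$. By (\ref{eqSlice}) and (\ref{eqBump}), for $\delta$ small this reads
$$\lim\Big(m_{i,x}(f)\,C_i^2+\sum_{j\ne i}\ \sum_{y\in C_i\cap C_j}m_{j,y}(f)\Big)\ge0 .$$
Letting $\delta\to0$ proves the lemma.
\end{proof}

\subsection{Negativity}
Let $\fh$ be the smallest $\nabla$-parallel bundle of subalgebras of $\fg$ on $A$ which contains the values of $\theta$ and $\theta^*$ on vectors tangent to $A$. It is self-adjoint.

The limits $W_\infty=\lim W$ form a non-zero parallel subbundle on $A$, stable under $\fh$. For $v$ tangent to $A$, the linear form $\la\Psi(v),\cdot\ra$ vanishes on $W_\infty$. Otherwise, since $m_{i,x}(\la\Psi(v),\xi\ra^2)$ is negligible, a hyperplane of $W$ would have positive weight. So $W_\infty^\perp$ is parallel, stable under $\fh$, and contains the generators of $\fh$. It therefore contains $\fh$, and $\fh\ne\fg$.

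\begin{lemma}\label{lemNeg}
There is $\Delta=\sum b_vA_v$, with all $b_v>0$, such that $\Delta\cdot A_v\le0$ for all $v$, with strict inequality for some $v$.
\end{lemma}

\begin{proof}
Suppose first that $\fh=0$. Then $\eta_1$ and $\eta_2$ restrict to zero on the image of $A$ in $X$. The class of $i(\eta_1\wedge\bar\eta_1+\eta_2\wedge\bar\eta_2)$ has positive square and is orthogonal to the components of this image. By the Hodge index theorem their intersection matrix is negative definite. So some positive combination of them is negative on each. The same coefficients work on $A$, which has at most the intersections present in $C$.

Now let $\fh\ne0$, and let $p\in\End\fg$ be the orthogonal projector onto $\fh$. Along $A$ it is killed by $\nabla$, $\theta$ and $\theta^*$. So it is a flat holomorphic section over $A\times\bC$ of the bundle associated with $\cP$. Near each point of $A$, extend it to a flat section $\tilde p$ on $X'\times\bC^*$, where $X'$ is a small ball in $X$.

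Consider the part of the Laurent series of $\tilde p$ with negative powers of $\zeta$, in a holomorphic frame of $\cP$. It vanishes on $A$. It is non-zero by Lemma \ref{lemInv}, because $\fh$ is not an ideal. Let $b_v\ge1$ be its order along $A_v$. This does not depend on the frame.

In coordinates with $A_v=\{z=0\}$, write $\tilde p=p^++z^{b_v}q$, where $p^+$ is holomorphic and $q$ has only negative powers of $\zeta$. We record three facts.
\begin{itemize}
\item The coefficient of $z^{b_v-1}$ in the equation $(\zeta\partial_z+\Omega_z)\tilde p=0$ shows that $q|_{z=0}=q_0(x)/\zeta$.
\item The polar part of the coefficient of $z^{b_v}$ in $(\zeta\partial_x+\Omega_x)\tilde p=0$ shows that $\theta(\partial_x)q_0=0$.
\item Insert $\tilde p$ in local equations of the orbit $G\cdot p$, and take the residue of the coefficient of $z^{b_v}$. This shows that $q_0$ lies in the tangent space $\fg\cdot p$.
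\end{itemize}

At a node of $A$, divide by $z^{b_v}x^{b_w}$ in place of $z^{b_v}$. Then the $q_0$ define a map to $\End\fg$ from a line bundle on $A$ whose degree on $A_v$ is $\Delta\cdot A_v$. The map is non-zero on each $A_v$, and its image is killed by the Higgs field of $A_v$. Since $\End\fg$ is a polystable Higgs bundle of degree zero on $A_v$, we get $\Delta\cdot A_v\le0$.

Suppose that equality holds for all $v$. Then the map vanishes nowhere, and its image is a parallel line on $A$ killed by $\theta$ and $\theta^*$. Hence it is killed by $\fh$. But $\fh$ acts completely reducibly on $\fg$, and the kernel of $\fg\to\fg\cdot p$ contains the centralizer of $\fh$. So $\fg\cdot p$ has no $\fh$-invariant vector, a contradiction.
\end{proof}

\subsection{Conclusion}
For a finite set $I$ of components, put $m_I=\sum_{v\in I}m_vA_v$. Let $t_v=m_v/b_v$ for $v\in I$, and $t_v=0$ otherwise. As in Zariski's lemma,
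$$m_I^2=\sum_{v\in I}\frac{m_v^2}{b_v}\,\Delta\cdot A_v-\sum_{v<w}b_vb_w\,(A_v\cdot A_w)\,(t_v-t_w)^2 .$$
By Lemma \ref{lemNeg}, this is at most a fixed negative number once $I$ is large.

On the other hand, $\sum_w|A_v\cdot A_w|=O(n_v)$ and $\sum n_vm_v<\infty$. So the double series $\sum m_vm_w\,A_v\cdot A_w$ converges absolutely. Its sum is the limit of the $m_I^2$, and it is non-negative by Lemma \ref{lemNef}. This contradiction proves Theorem \ref{thmVan}. \qed

\section{Jump loci and applications}\label{secEnd}

\subsection{Proof of Theorem \ref{thmMain}}
There are only finitely many fibrations of $X$ over hyperbolic orbifold curves \cite[\S2]{CS}. Let $F_1,\dots,F_s$ be smooth fibers of these. A Zariski dense $\rho$ can come only from such a fibration, and its restriction to $F_l$ is either central or dense. So $\rho\in\mb^\circ(X,G)$ if and only if $H^0(F_l,\fg)=0$ for all $l$. Zariski density is an open condition \cite{AB}. Hence the set $\cN$ in the theorem is a locally closed subvariety of the affine variety $\mb(X,G)$. It is defined over $\bQ$, for the split form of $G$.

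By Theorem \ref{thmVan}, every point of $\cN$ has nilpotent Higgs field. The set of such points in $\mb(X,G)$ is compact, since the Hitchin map is proper and the non-abelian Hodge correspondence is a homeomorphism \cite{Si4}. A relatively compact locally closed subvariety of an affine variety is finite. So $\cN$ is finite. Its points are defined over $\bar\bQ$ and are permuted by the Galois group.

Rescaling the Higgs field by $\bC^*$ preserves the dimensions of the cohomology groups of every $V_\lambda$, on $X$ and on the $F_l$ \cite{Si1}. It therefore preserves Zariski density, which for a reductive representation means that $H^0(X,V_\lambda)=0$ for all $\lambda\ne0$. So $\bC^*$ preserves the finite set $\cN$, and fixes each of its points. Thus each point of $\cN$, together with all its Galois conjugates, underlies a complex variation of Hodge structure. By the proof of \cite[Theorem 5]{Si1}, it is a direct factor of a rational variation. This variation is integral once the point is integral.

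We prove integrality as in \cite{EG,KP}. Choose a finite place $\ell$ of $\bar\bQ$ at which all points of $\cN$ are integral, and let $\ell'$ be any finite place. Spread out $X$ and the $F_l$, and take a smooth fiber $X_0$ over a finite field of large characteristic $p$. The $\ell$-adic closures of the monodromy groups of the points of $\cN$ have order prime to $p$. So these points descend to the geometric fiber $\bar X_0$.

Conversely, an $\ell$-adic or $\ell'$-adic $G$-local system on $\bar X_0$ gives a local system on $X$ which is integral at that place. It has the same monodromy group, and the same twisted Betti numbers on $X$ and on the $F_l$. In particular Frobenius permutes $\cN$. After a finite extension of the ground field, all points of $\cN$ extend to $G$-local systems on $X_0$, as in \cite[\S5]{KP}.

By Drinfeld's theorem \cite[Theorem 1.4.1]{Dr}, the pro-semisimple completion of $\pi_1(X_0)$ does not depend on the place, compatibly with Frobenius classes. This gives a bijection between conjugacy classes of Zariski dense $\ell$-adic and $\ell'$-adic $G$-local systems on $X_0$.

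The companions of the points of $\cN$ have dense geometric monodromy, since it is normal with abelian quotient. All the associated local systems are pure \cite{La}. Their Betti numbers on smooth projective varieties are thus determined by $L$-functions, and so the companions again define points of $\cN$.

These points are distinct. Indeed, two dense systems on $X_0$ which are geometrically isomorphic differ by a character of the Galois group of the ground field with values in the finite center of $G$, and the bijection respects such twists. We have produced $\#\cN$ points of $\cN$ which are integral at $\ell'$. So all points of $\cN$ are integral at every finite place. \qed

\subsection{Proof of Corollary \ref{corGV}}
By Theorem \ref{thmMain}, $H^1(X,V_\lambda)=0$ for all but finitely many $\lambda$. The abelianization of the prounipotent radical is $\prod_\lambda H^1(\Gamma,V_\lambda)^*\otimes V_\lambda$ by \cite{Ha}, which gives (1). For (2), density gives $H^0(X,V_\lambda)=0$ for $\lambda\ne0$, and Poincar\'e duality takes care of $H^3$ and $H^4$. \qed

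\subsection{Proof of Corollary \ref{corSing}}
Let $X\to Y^\nu\to Y$ be a resolution, factored through the normalization. The map $\pi_1(X)\to\pi_1(Y^\nu)$ is onto, so $H^1(Y^\nu,V_\lambda)$ injects into $H^1(X,V_\lambda)$. By Theorem \ref{thmMain} it vanishes for all but finitely many $\lambda$. If $Y$ is unibranch, then $Y^\nu\to Y$ is a homeomorphism. \qed

\begin{thebibliography}{BMZ}
\bibitem[AB]{AB} N. A'Campo, M. Burger, \emph{R\'eseaux arithm\'etiques et commensurateur d'apr\`es G. A. Margulis}, Invent. Math. 116 (1994).
\bibitem[Ar]{Ar} D. Arapura, \emph{Geometry of cohomology support loci for local systems I}, J. Algebraic Geom. 6 (1997).
\bibitem[Be]{Be} A. Beauville, \emph{Annulation du $H^1$ pour les fibr\'es en droites plats}, Lecture Notes in Math. 1507 (1992).
\bibitem[BMZ]{BMZ} J.-M. Bismut, X. Ma, W. Zhang, \emph{Asymptotic torsion and Toeplitz operators}, J. Inst. Math. Jussieu 16 (2017).
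\bibitem[BoW]{BoW} A. Borel, N. Wallach, \emph{Continuous cohomology, discrete subgroups, and representations of reductive groups}, 2nd ed., AMS, 2000.
\bibitem[BR]{BR} N. Budur, M. Rubi\'o, \emph{L-infinity pairs and applications to singularities}, arXiv preprint, April 2018.
\bibitem[BW]{BW} N. Budur, B. Wang, \emph{Absolute sets and the decomposition theorem}, Ann. Sci. \'Ec. Norm. Sup\'er. 53 (2020).
\bibitem[Co]{Co} K. Corlette, \emph{Flat $G$-bundles with canonical metrics}, J. Differential Geom. 28 (1988).
\bibitem[CS]{CS} K. Corlette, C. Simpson, \emph{On the classification of rank-two representations of quasiprojective fundamental groups}, Compos. Math. 144 (2008).
\bibitem[Dr]{Dr} V. Drinfeld, \emph{On the pro-semisimple completion of the fundamental group of a smooth variety over a finite field}, Adv. Math. 327 (2018).
\bibitem[EG]{EG} H. Esnault, M. Groechenig, \emph{Cohomologically rigid local systems and integrality}, Selecta Math. 24 (2018).
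\bibitem[Fr]{Fr} J. Frisch, \emph{Points de platitude d'un morphisme d'espaces analytiques complexes}, Invent. Math. 4 (1967).
\bibitem[GL]{GL} M. Green, R. Lazarsfeld, \emph{Higher obstructions to deforming cohomology groups of line bundles}, J. Amer. Math. Soc. 4 (1991).
\bibitem[GS]{GS} L. Guerrero S\'anchez, H. Souza, \emph{Asymptotics of rational representations for algebraic groups}, arXiv:2405.17360.
\bibitem[Ha]{Ha} R. Hain, \emph{The Hodge de Rham theory of relative Malcev completion}, Ann. Sci. \'Ec. Norm. Sup\'er. 31 (1998).
\bibitem[KP]{KP} C. Klevdal, S. Patrikis, \emph{$G$-rigid local systems are integral}, arXiv:2009.07350.
\bibitem[Ko]{Ko} J. J. Kohn, \emph{Subellipticity of the $\bar\partial$-Neumann problem on pseudo-convex domains: sufficient conditions}, Acta Math. 142 (1979).
\bibitem[Kol]{Kol} J. Koll\'ar, \emph{Shafarevich maps and automorphic forms}, Princeton Univ. Press, 1995.
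\bibitem[La]{La} L. Lafforgue, \emph{Chtoucas de Drinfeld et correspondance de Langlands}, Invent. Math. 147 (2002).
\bibitem[No]{No} M. Nori, \emph{Zariski's conjecture and related problems}, Ann. Sci. \'Ec. Norm. Sup\'er. 16 (1983).
\bibitem[Ra]{Ra} M. S. Raghunathan, \emph{On the first cohomology of discrete subgroups of semisimple Lie groups}, Amer. J. Math. 87 (1965).
\bibitem[Si1]{Si1} C. Simpson, \emph{Higgs bundles and local systems}, Publ. Math. IH\'ES 75 (1992).
\bibitem[Si2]{Si2} C. Simpson, \emph{Subspaces of moduli spaces of rank one local systems}, Ann. Sci. \'Ec. Norm. Sup\'er. 26 (1993).
\bibitem[Si3]{Si3} C. Simpson, \emph{Some families of local systems over smooth projective varieties}, Ann. of Math. 138 (1993).
\bibitem[Si4]{Si4} C. Simpson, \emph{Moduli of representations of the fundamental group of a smooth projective variety II}, Publ. Math. IH\'ES 80 (1994).
\bibitem[Tr]{Tr} Q. A. Tran, \emph{Rank two cohomology jump loci on projective varieties}, arXiv:2610.36251.
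\end{thebibliography}

\end{document}
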